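\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\PSH}{PSH}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\B}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}

\title{Global stability of K\"ahler-Ricci flow on Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a Fano variety with log terminal singularities which carries a K\"ahler-Ricci soliton. We show that the weak modified K\"ahler-Ricci flow of a closed positive current converges to a soliton exactly when the current has trivial multiplier ideal. The initial datum need not be small, bounded or invariant. The convergence is uniform for the potentials and smooth on the regular part. Its rate is $e^{-\lambda t}$, where $\lambda$ is the spectral gap of the soliton, and this rate is attained. The main tool is an inequality, valid on every such variety with or without a soliton, which bounds the entropy along the flow by the entropy of an arbitrary metric.
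\end{abstract}
\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{Ham} preserves the K\"ahler condition. On a Fano manifold $M$ one runs it in the normalized form
\begin{equation}\label{KRF}
\p_t\om(t)=-\Ric(\om(t))+\om(t),\qquad \om(0)=\om_0\in 2\pi c_1(M),
\end{equation}
and by Cao \cite{Cao} the solution exists for all time. Song-Tian \cite{ST} extended the flow to \emph{$\Q$-Fano varieties}, that is, normal projective varieties with log terminal singularities and ample $-K_M$. We work in this generality. Write $\om(t)=i\p\db\phi_t$, where $\phi_t$ is a plurisubharmonic (psh) metric on $-K_M$ in additive notation, so that $e^{-\phi_t}$ is a measure. With $\MA$ the Monge-Amp\`ere measure normalized to have mass one, \eqref{KRF} becomes
\begin{equation}\label{pot}
\dot\phi_t=\log\frac{\MA(\phi_t)}{e^{-\phi_t}},\qquad \phi_0=\phi .
\end{equation}
For unbounded $\phi$, the \emph{weak flow} is the decreasing limit of the flows of bounded approximations, as in Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL}.

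A \emph{K\"ahler-Ricci soliton} $(\om,X)$ is a K\"ahler metric on the regular part $M^\circ$, of total volume $(2\pi c_1(M))^n$, with $\Ric(\om)=\om+L_X\om$ for a holomorphic vector field $X$. Pulling \eqref{KRF} back by the flow of $\Re X$ gives the \emph{modified flow}
\begin{equation}\label{MKRF}
\p_t\om(t)=-\Ric(\om(t))+\om(t)+L_{\Re X}\,\om(t),
\end{equation}
of which $\om$ is a fixed point. The stability problem asks which initial data are attracted by the solitons, and how fast.

For smooth $M$, Zheng \cite{Zh} proved Cheeger-Gromov convergence when the initial potential is small in $L^\infty$ and has volume density bounded in $L^p$. He proved exponential convergence of \eqref{MKRF} when the potential is moreover invariant under $\Im X$; see also Zhu \cite{Zhu}. For invariant smooth data smallness is unnecessary, by Tian-Zhu \cite{TZ}, Tian-Zhang-Zhang-Zhu \cite{TZZZ}, Phong-Song-Sturm-Weinkove \cite{PSSW} and Guo-Phong-Sturm \cite{GPS}. For arbitrary smooth data, Dervan-Sz\'ekelyhidi \cite{DS} obtained convergence modulo automorphisms, without a rate. Their proof rests on the solution of the Hamilton-Tian conjecture \cite{CW,CSW}.

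For singular $M$, the convergence results we know of hold in the weak topology. Berman-Boucksom-Eyssidieux-Guedj-Zeriahi \cite{BBEGZ} proved weak convergence when the Mabuchi functional is proper. Berman-Witt Nystr\"om \cite{BWN} proved it modulo automorphisms for solitons, in the torus invariant setting and under a properness assumption. Recently Chu-Darvas-Liu \cite{CDL} proved $L^1$ convergence of the inverse Monge-Amp\`ere flow on K\"ahler-Einstein varieties.

In this paper we determine the whole basin of attraction and the exact rate. Let $\Delta=\operatorname{tr}_\om i\p\db$. We shall see that $-(\Delta+\Re X)$ has discrete spectrum, contained in $\{0\}\cup[1,\infty)$. Let $1+\lambda$ be its smallest eigenvalue greater than $1$.

\begin{thm}\label{main}
Let $M$ be a $\Q$-Fano variety with a K\"ahler-Ricci soliton $(\om,X)$, and let $\phi$ be any psh metric on $-K_M$. Let $\om(t)=i\p\db\phi(t)$ be the weak modified flow starting from $\om_0=i\p\db\phi$.
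\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item If $\int_Me^{-\phi}<\infty$, then after a finite time $\phi(t)$ is bounded on $M$ and smooth on $M^\circ$. There is a soliton $(\om_\infty=i\p\db\phi_\infty,X)$ such that for large $t$, all $k$ and all compact $K\subset M^\circ$,
\[
\osc_M(\phi(t)-\phi_\infty)\le Ce^{-\lambda t},\qquad \|\om(t)-\om_\infty\|_{C^k(K)}\le C_{k,K}e^{-\lambda t}.
\]
\item If $\int_Me^{-\phi}=\infty$, then either $\phi(t)\equiv-\infty$ after a finite time, or no soliton is a weak limit point of $\om(t)$, even modulo automorphisms.
\item The rate is attained. There are initial data $\om+\eps\, i\p\db f_0$, with $f_0\in C_c^\infty(M^\circ)$ and $\eps$ arbitrarily small, for which $\osc_M(\phi(t)-\phi_\infty)\ge ce^{-\lambda t}$ with $c>0$.
\item The map $\om_0\mapsto\om_\infty$ is defined in a weak neighborhood of every current with bounded potentials. It is continuous at that current, from the weak topology to the uniform topology of potentials. In particular, currents weakly close to $\om$ flow to solitons close to $\om$.
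\end{enumerate}
\end{thm}

To our knowledge, (i) is new even for smooth $M$ and a smooth non-invariant $\om_0$. For $X=0$ it contains the following statement, which improves \cite[Theorem C]{BBEGZ}.

\begin{thm}\label{KE}
On a K\"ahler-Einstein $\Q$-Fano variety, the weak flow \eqref{KRF} of any current with $\int_Me^{-\phi}<\infty$ converges to a K\"ahler-Einstein metric at the rate $e^{-\lambda t}$, uniformly for the potentials and smoothly on $M^\circ$.
\end{thm}

We use neither Perelman's estimates nor the Hamilton-Tian conjecture. They are replaced by an inequality for the entropy, or $H$-functional,
\[
H(\psi)=\int_M\log\frac{\mu_\psi}{\MA(\psi)}\,d\mu_\psi\in[0,\infty],\qquad \mu_\psi=\frac{e^{-\psi}}{\int_Me^{-\psi}} .
\]

\begin{thm}\label{ent}
Let $M$ be any $\Q$-Fano variety, let $\phi,\psi$ be bounded psh metrics on $-K_M$, and let $\phi_t$ solve \eqref{pot}. Then for all $T>0$,
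\[
H(\phi_T)\le\frac1T\int_0^TH(\phi_t)\,dt\le H(\psi)+\frac{\osc_M(\phi-\psi)}{T}.
\]
In particular, $H(\phi_t)$ decreases to the infimum of $H$ over all bounded psh metrics.
\end{thm}

For smooth $M$ the last assertion is due to Dervan-Sz\'ekelyhidi \cite{DS}. The use of Berndtsson's convexity theorem to bound $H$ from below goes back to He \cite{He}. A finite dimensional counterpart is Hirai's theorem \cite{Hi} that generalized gradient flows on certain Hadamard manifolds minimize a convex function of the gradient.

The proof of Theorem \ref{main} goes as follows. The time-$t$ map of \eqref{pot} is monotone and concave. This implies that the difference of two solutions cannot concentrate at the singular set, which is our substitute for global Schauder estimates. Next, Theorem \ref{ent} shows that the entropy becomes almost minimal, uniformly along a segment of initial data. Metrics of almost minimal entropy avoid an annulus around the orbit of the soliton, so connectedness gives convergence modulo automorphisms. Such a continuity argument in the initial datum was used by Tian-Zhu \cite{TZ2} and in \cite{TZZZ}. A blow-up argument then gives local stability of \eqref{MKRF} without invariance, and local stability in turn removes the automorphisms. The sharp rate comes from a second use of the entropy inequality, which shows that the nonlinear term is of order $3/2$. We do not treat log pairs, nor Gromov-Hausdorff convergence for singular $M$.

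Section \ref{S2} collects known results, and Section \ref{S3} contains the smoothing and compactness estimates. Theorem \ref{ent} is proved in Section \ref{S4}. Convergence modulo automorphisms is proved in Section \ref{S5}, and exponential convergence in Section \ref{S6}. In Section \ref{S7} we pass to unbounded data and finish the proof of Theorem \ref{main}.

\section{Notations and basic results}\label{S2}

Let $n=\dim M\geq 1$ and $G=\operatorname{Aut}_0(M)$. Let $\PSH$ be the set of psh metrics on $-K_M$, and $\B$ the subset of bounded ones. The group $G$ acts canonically on $-K_M$, with $g^*(e^{-\phi})=e^{-g^*\phi}$. We write $\|\cdot\|$ for the sup norm of a function and for the total variation of a measure. Put
\[
\om_\phi=i\p\db\phi,\qquad \cL(\phi)=-\log\int_Me^{-\phi},\qquad h_\phi=\log\frac{\mu_\phi}{\MA(\phi)} .
\]
Both $\cL$ and $H$ are $G$-invariant. The $(1,0)$ gradient for a K\"ahler metric $\om_\phi$ is defined by $\iota_{\nabla f}\om_\phi=i\db f$.

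Fix a continuous $\phi^*\in\B$ which is smooth and K\"ahler on $M^\circ$. From Section \ref{S5} on it will be the soliton. Put $\mu=\mu_{\phi^*}$ and $\B_A=\{\phi\in\B:\|\phi-\phi^*\|\le A\}$. Pluripotential theory is carried out on a log resolution $Y\to M$ which is an isomorphism over $M^\circ$. On $Y$ the density of $\mu$ lies in $L^r$ for some $r>1$.

\begin{thm}[Song-Tian \cite{ST}, Boucksom-Guedj \cite{BG}, Guedj-Lu-Zeriahi \cite{GLZ}]\label{flow}
There is a semigroup $\Phi_t:\B\to\B$ such that $\phi_t=\Phi_t\phi$ is bounded on bounded time intervals, is a smooth K\"ahler solution of \eqref{pot} on $(0,\infty)\times M^\circ$, and tends to $\phi$ in $L^1$ as $t\to0$. Moreover:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item For $\phi\in\B_A$ and $t$ in a compact subset of $(0,\infty)$, $\dot\phi_t$ is uniformly bounded on $M^\circ$. On compact subsets of $M^\circ$, the $\om_{\phi_t}$ are uniformly positive and all derivatives of $\phi_t$ are uniformly bounded.
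\item Let $\rho_t\in\B$ be a bounded family, locally uniformly Lipschitz in $t>0$, whose $L^1$ limit at $t=0$ is at most $\phi$. If $\MA(\rho_t)\ge e^{\dot\rho_t-\rho_t}$, then $\rho_t\le\Phi_t\phi$.
\item $\Phi_t$ is continuous along decreasing sequences in $\B$ with limit in $\B$.
\item If $\phi$ is continuous, then $\phi_t$ is the only solution which is bounded on bounded time intervals, continuous on $[0,\infty)\times M^\circ$ and smooth there for $t>0$.
\end{enumerate}
\end{thm}

For $\phi\in\PSH$, let $\Phi_t\phi$ be the decreasing limit of $\Phi_t\phi_j$, where $\B\ni\phi_j\searrow\phi$. It is psh or identically $-\infty$. By (iii) it does not depend on the sequence, and the semigroup property persists. By (ii) and the concavity of $\log\det$, the map $\Phi_t$ is monotone, commutes with $G$, and satisfies
\begin{equation}\label{conc}
\Phi_t(\phi+c)=\Phi_t\phi+e^tc,\qquad \Phi_t((1-\delta)\phi+\delta\psi)\ge(1-\delta)\Phi_t\phi+\delta\Phi_t\psi
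\end{equation}
for $c\in\R$ and $\delta\in[0,1]$. Hence $\Phi_t$ multiplies the sup norm and the oscillation of a difference by at most $e^t$.

Along a solution with $\phi\in\B$, write $h_t,\mu_t,H_t,\Delta_t$ for the objects attached to $\phi_t$. Then $\dot\phi_t=\cL(\phi_t)-h_t$, so $h_t$ is bounded for $t>0$. Differentiating gives
\begin{equation}\label{evol}
\tfrac{d}{dt}\cL(\phi_t)=\cL(\phi_t)-H_t,\qquad \p_t\mu_t=(h_t-H_t)\mu_t,\qquad \dot h_t=\Delta_th_t+h_t-H_t .
\end{equation}
The \emph{normalized solution} $\tilde\phi_t=\phi_t-\int_0^t\cL(\phi_s)\,ds$ satisfies
\begin{equation}\label{norm}
\p_t\tilde\phi_t=-h_t,\qquad \tfrac d{dt}\cL(\tilde\phi_t)=-H_t .
\end{equation}

Let $E$ be the Monge-Amp\`ere energy. It is monotone, $E(\phi+c)=E(\phi)+c$, and
\begin{equation}\label{Econc}
E(\phi)-E(\psi)\le\int_M(\phi-\psi)\MA(\psi)\qquad(\phi,\psi\in\B).
\end{equation}
Let $P(f)$ be the largest psh metric below $f$, and $P(\phi,\psi)=P(\min(\phi,\psi))$.

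\begin{thm}\label{pp}
The following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item \textup{(\cite{EGZ})} A probability measure with density in $L^r(Y)$, $r>1$, equals $\MA(\psi)$ for some $\psi\in\B$. The oscillation of $\psi-\phi^*$ is bounded in terms of $r$ and the $L^r$ norm.
\item \textup{(\cite{GLZ1,GZb})} If $f$ is a bounded, upper semicontinuous, quasi-continuous metric, then $\MA(P(f))$ is carried by $\{P(f)=f\}$. If $\rho\le\psi$ in $\B$, then $\MA(\rho)\le\MA(\psi)$ on $\{\rho=\psi\}$.
\item \textup{(\cite{Be,BBEGZ,Da})} Any $\psi,\phi\in\B$ are joined by a weak geodesic $(\gamma_s)_{0\le s\le1}$, the largest subgeodesic with $\gamma_0\le\psi$ and $\gamma_1\le\phi$. It is convex in $s$ and $\|\phi-\psi\|$-Lipschitz. Along it $E$ is affine and $\cL$ is convex.
\item \textup{(\cite[Proposition 1.4]{BBEGZ})} There are $\alpha,C>0$ with $\int e^{-\alpha(\phi-\phi^*)}d\mu\le C$ for all $\phi\in\PSH$ such that $\sup(\phi-\phi^*)=0$.
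\item \textup{(\cite{DK})} If $\phi_j\in\PSH$ tends to $\phi\in\B$ in $L^1$, then for every $p>0$ we have $\limsup_j\int e^{-p(\phi_j-\phi^*)}d\mu<\infty$.
\item \textup{(\cite{GuZh})} If $\phi\in\PSH$ and $\int e^{-\phi}<\infty$, then $\int e^{-p(\phi-\phi^*)}d\mu<\infty$ for some $p>1$.
\end{enumerate}
\end{thm}

Item (v) is the Demailly-Koll\'ar theorem on $Y$ combined with H\"older's inequality. Item (vi) is strong openness on $Y$, where $\mu$ is locally comparable to $|s|^2e^{-w}dV$ with $s$ holomorphic and $w$ psh.

\begin{thm}[Berman-Witt Nystr\"om \cite{BWN}]\label{BWN}
A K\"ahler-Ricci soliton $(\om,X)$ is the curvature of a continuous metric in $\B$. Its Ricci potential $\theta$ is bounded, $X=\nabla\theta$, and $\Im X$ generates a compact torus preserving $\om$. Any two solitons differ by an element of $G$.
\end{thm}

Choose sections $s_i$ of some $-mK_M$ whose common zero set is $M\setminus M^\circ$. For $0<b<1$, put
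\begin{equation}\label{chi}
\chi=(1-b)\phi^*+\frac bm\log\sum|s_i|^2-\mathrm{const}\le\phi^* .
\end{equation}
Let $\zeta_k=\zeta((\chi-\phi^*)/k)$, where $0\le\zeta\le1$ is smooth and nondecreasing, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Then $\zeta_k\in C_c^\infty(M^\circ)$ and $\zeta_k\nearrow1$. For $v=\max(\chi-\phi^*,-2k)$, integration by parts gives $\int i\p v\wedge\db v\wedge\om_\phi^{n-1}\le Ck$. So for all $\phi\in\B$ which are smooth and K\"ahler on $M^\circ$,
\begin{equation}\label{cut}
\int_M|\db\zeta_k|^2_{\om_\phi}\MA(\phi)\le C/k .
\end{equation}

The next lemma is Futaki's inequality \cite{Fu}. On a singular variety we follow the approach of \cite[Appendix C]{BBEGZ}.

\begin{lem}\label{poin}
Let $\phi\in\B$ be smooth and K\"ahler on $M^\circ$. Let $f\in C^\infty(M^\circ)\cap L^2(\mu_\phi)$ have mean zero. Then $\int|f|^2d\mu_\phi\le\int|\db f|^2_{\om_\phi}d\mu_\phi$. If equality holds, then $\nabla f$ is holomorphic.
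\end{lem}
\begin{proof}
We may assume $\db f\in L^2$. Fix a complete K\"ahler metric $\hat\om$ on $M^\circ$ \cite{De}, and define $\db^*$ using $\hat\om$ and $\mu_\phi$. By normality, holomorphic functions on $M^\circ$ are constant. So $f$ lies in the closure of the image under $\db^*$ of the $\db$-closed $(0,1)$-forms. By completeness, there are smooth compactly supported forms $\beta_k$ with $\db^*\beta_k\to f$ and $\db\beta_k\to0$ in $L^2$.

Let $Z_k$ be the $(1,0)$ vector field which is $\hat\om$-dual to $\beta_k$. The Bochner-Kodaira identity and an integration by parts give
\[
\int\big(|Z_k|^2_{\om_\phi}+|\db Z_k|^2_{\hat\om}\big)d\mu_\phi\to\int|f|^2d\mu_\phi,\qquad
\int\langle\nabla f,Z_k\rangle_{\om_\phi}d\mu_\phi\to\int|f|^2d\mu_\phi .
\]
The inequality follows from Cauchy-Schwarz. Equality forces $Z_k\to\nabla f$ and $\db Z_k\to0$ in $L^2_{loc}$.
\end{proof}

\section{Smoothing and compactness}\label{S3}

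The first lemma adapts a subsolution of Guedj-Zeriahi \cite{GZ}.

\begin{lem}\label{smooth}
Let $1<p<p'$ and $A\ge1$. Put $t_p=\log\frac p{p-1}$ and $a(t)=p-(p-1)e^t$. If $\phi\in\PSH$ satisfies $\phi\le\phi^*+A$ and $\int e^{-p'(\phi-\phi^*)}d\mu\le A$, then
\begin{equation}\label{low}
\Phi_t\phi\ge a(t)\phi+(1-a(t))\phi^*-\eps(t)\qquad(0\le t\le t_p).
\end{equation}
Here $\eps(t)$ depends only on $p,p',A$, and tends to $0$ as $t\to0$. In particular, for $t\ge t_p$ the metric $\Phi_t\phi$ is bounded in terms of $p,p',A,t$.
\end{lem}
\begin{proof}
By approximation we may assume $\phi\in\B$. By H\"older's inequality, the density of $e^{-p(\phi-\phi^*)}\mu$ is bounded in $L^r(Y)$ for some $r>1$. Its mass is at least $e^{-pA}$. Theorem \ref{pp}(i) gives $\psi\in\B$ with $\phi^*-C\le\psi\le\phi^*$ and
\[
\MA(\psi)\ge C^{-1}e^{(p-1)\phi^*-p\phi}\ge C^{-1}e^{(p-1)\psi-p\phi}.
\]
Let $c(t)$ solve $\dot c-c=n\log(1-a)-\log C$ with $c(0)=0$, and put $\rho_t=a\phi+(1-a)\psi+c$. Since $\dot a=a-p$, we have $\dot\rho_t-\rho_t=(p-1)\psi-p\phi+\dot c-c$. Hence $\MA(\rho_t)\ge(1-a)^n\MA(\psi)\ge e^{\dot\rho_t-\rho_t}$, and Theorem \ref{flow}(ii) gives \eqref{low}. Finally $a(t_p)=0$, and $\Phi_t\phi\le\Phi_t\phi^*+e^tA$.
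\end{proof}

In particular, $\Phi_t\phi\ge\phi-o(1)$ uniformly as $t\to0$ when $\phi\in\B$. Also, by Theorem \ref{pp}(iv), for any given $t>0$ the metric $\Phi_t\chi$ is bounded if $b$ in \eqref{chi} is small.

\begin{lem}\label{LY}
For all $t,A,\eta>0$ there is a compact set $K\subset M^\circ$ such that
\[
\|\Phi_t\phi-\Phi_t\psi\|\le e^t\sup_K|\phi-\psi|+\eta\|\phi-\psi\|\qquad(\phi,\psi\in\B_A).
\]
\end{lem}
\begin{proof}
Choose $\chi\le\phi^*-A$ as in \eqref{chi} with $\Phi_t\chi$ bounded. For $R\ge2A$, let $K=\{\chi\ge\phi^*-A-R\}$ and $\delta=\|\phi-\psi\|/R\le1$. We have $\chi\le\psi$ on $M$, and $\chi\le\psi-R$ off $K$. Hence
\[
(1-\delta)\psi+\delta\chi\le\phi+\sup_K|\phi-\psi|\quad\text{on }M .
\]
Applying $\Phi_t$ and using \eqref{conc} gives
\[
\Phi_t\psi-\Phi_t\phi\le e^t\sup_K|\phi-\psi|+\delta\|\Phi_t\psi-\Phi_t\chi\| .
\]
The last norm is bounded independently of $\psi$ and $R$. Take $R$ large, and exchange $\phi$ and $\psi$.
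\end{proof}

\begin{prop}\label{cpt}
Let $\phi_j\in\PSH$ satisfy $\phi_j\le\phi^*+A$ and $\limsup_j\int e^{-p(\phi_j-\phi^*)}d\mu<\infty$ for every $p$. Along a subsequence, $\Phi_t\phi_j$ converges uniformly to some $\rho_t\in\B$ for every $t>0$. Moreover $\rho_{s+t}=\Phi_s\rho_t$ and $H(\Phi_t\phi_j)\to H(\rho_t)$.
\end{prop}
\begin{proof}
Fix $t>0$. By Lemma \ref{smooth}, $\Phi_{t/3}\phi_j$ is uniformly bounded for large $j$. By Theorem \ref{flow}(i), a subsequence of $\Phi_{2t/3}\phi_j$ converges locally uniformly on $M^\circ$. By Lemma \ref{LY}, $\Phi_t\phi_j$ is then uniformly Cauchy. Take a diagonal subsequence for $t=1/k$, and use that $\Phi_s$ is Lipschitz. The Ricci potentials of $\Phi_t\phi_j$ are uniformly bounded and converge locally on $M^\circ$, so the entropies converge.
\end{proof}

\section{Decay of the entropy}\label{S4}

\begin{lem}\label{mono}
For $\phi\in\B$, the entropy $H_t$ is nonincreasing on $(0,\infty)$. If it is constant on an interval, then $\om_{\phi_t}$ is a soliton for almost every $t$ in that interval.
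\end{lem}
\begin{proof}
By \eqref{evol},
\[
\frac d{dt}\int\zeta_k^2h_t\,d\mu_t=\int\Big(\zeta_k^2\big[(h_t-H_t)(1+h_t)-|\db h_t|^2\big]-2\zeta_k\Re\langle\db\zeta_k,\db h_t\rangle\Big)d\mu_t .
\]
Integrate over $[a,b]\subset(0,\infty)$, where $h_t$ is bounded. Cauchy-Schwarz and \eqref{cut} show first that $|\db h_t|^2$ is integrable in space and time, and then that the last term tends to $0$ as $k\to\infty$. Thus
\[
H_a-H_b=\int_a^b\!\!\int\big(|\db h_t|^2-(h_t-H_t)^2\big)d\mu_t\,dt .
\]
Now apply Lemma \ref{poin}. If $\nabla h_t$ is holomorphic, then $\Ric(\om_{\phi_t})-\om_{\phi_t}=i\p\db h_t=L_{\nabla h_t}\om_{\phi_t}$.
\end{proof}

Fix $\psi\in\B$. For $\varphi\in\B$ and $\tau>0$, define
\[
U(\varphi)=E(\psi)-E(P(\varphi,\psi)),\qquad W_\tau(\varphi)=\int_\R U(\varphi-\tau\sigma)\,e^{-\sigma}d\sigma .
\]
The quantity $U$ is one of the two terms in Darvas' formula for the $d_1$ distance \cite{Da}. It is nonnegative, nonincreasing and $1$-Lipschitz in $\varphi$, and it vanishes if $\varphi\ge\psi$. We shall use the identity
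\begin{equation}\label{exp}
\int_\R(\sigma+x)_+e^{-\sigma}d\sigma=e^x .
\end{equation}

\begin{lem}\label{U}
Let $\varphi,\varphi'\in\B$, and let $\gamma$ be the geodesic from $\psi$ to $\varphi$. Then
\begin{gather}
U(\varphi')-U(\varphi)\le\int_{\{P(\varphi',\psi)=\varphi'\}}(\varphi-\varphi')_+\MA(\varphi'),\label{U1}\\
\tau\int_Me^{-\dot\gamma_0/\tau}\MA(\psi)\le W_\tau(\varphi).\label{U2}
\end{gather}
\end{lem}
\begin{proof}
Put $P=P(\varphi,\psi)$ and $P'=P(\varphi',\psi)$. By \eqref{Econc}, $U(\varphi')-U(\varphi)\le\int(P-P')\MA(P')$. By Theorem \ref{pp}(ii), $\MA(P')$ is carried by $\{P'=\psi\}\cup\{P'=\varphi'\}$. On the first set $P-P'\le0$. On the second, $P-P'\le\varphi-\varphi'$ and $\MA(P')\le\MA(\varphi')$. This proves \eqref{U1}.

Let $\beta$ be the geodesic from $\psi$ to $P(\varphi-\tau\sigma,\psi)$. Geodesics are monotone in their endpoints, so $\beta_s\le\min(\psi,\gamma_s-s\tau\sigma)$. Since $E$ is affine along $\beta$, \eqref{Econc} gives
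\[
sU(\varphi-\tau\sigma)=E(\psi)-E(\beta_s)\ge\int(\psi-\beta_s)\MA(\psi)\ge\int(s\tau\sigma+\psi-\gamma_s)_+\MA(\psi).
\]
Divide by $s$ and let $s\to0$. Then integrate against $e^{-\sigma}d\sigma$ and use \eqref{exp}.
\end{proof}

\begin{prop}\label{key}
Let $\phi,\psi\in\B$. Assume either that $\tau=0$ and $\phi\ge\psi$, or that $\tau>0$ and $W_\tau(\phi)\le\tau$. Then $W_{T+\tau}(\tilde\phi_T)\le T+\tau$ for every $T>0$. Moreover, there is a function $v$ with $\|v\|\le\|\tilde\phi_T-\psi\|/(T+\tau)$ such that
\begin{equation}\label{v}
\int_Me^v\MA(\psi)\le1,\qquad \int_0^TH_t\,dt\le\cL(\phi)-\cL(\psi)+(T+\tau)\int_Mv\,d\mu_\psi .
\end{equation}
This function satisfies $\int v\,d\mu_\psi\le H(\psi)$.
\end{prop}
\begin{proof}
Fix $\sigma\in\R$ and put $\varphi_t=\tilde\phi_t-(t+\tau)\sigma$, so that $\dot\varphi_t=-h_t-\sigma$. The function $U(\varphi_t)$ is locally Lipschitz for $t>0$. Apply \eqref{U1} with $\varphi'=\varphi_t$ and $\varphi=\varphi_{t-\delta}$, and let $\delta\to0$. For almost every $t$ we get
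\[
\frac d{dt}U(\varphi_t)\le\int(h_t+\sigma)_+\MA(\phi_t).
\]
Since $\varphi_t\ge\varphi_0-o(1)$ as $t\to0$, it follows that
\[
U(\tilde\phi_T-(T+\tau)\sigma)\le U(\phi-\tau\sigma)+\int_0^T\!\!\int(h_t+\sigma)_+\MA(\phi_t)\,dt .
\]
Integrate against $e^{-\sigma}d\sigma$. By hypothesis, the first term on the right contributes at most $\tau$. By \eqref{exp}, the second contributes $\int_0^T\!\int e^{h_t}\MA(\phi_t)\,dt=T$. Thus $W_{T+\tau}(\tilde\phi_T)\le T+\tau$.

Let $\gamma$ be the geodesic from $\psi$ to $\tilde\phi_T$, and put $v=-\dot\gamma_0/(T+\tau)$. The first inequality in \eqref{v} is \eqref{U2}. By \eqref{norm} and the convexity of $\cL$ along $\gamma$,
\[
\cL(\phi)-\int_0^TH_t\,dt=\cL(\tilde\phi_T)\ge\cL(\psi)+\int\dot\gamma_0\,d\mu_\psi ,
\]
which is the second. Finally, Jensen's inequality gives $\int v\,d\mu_\psi\le H(\psi)+\log\int e^v\MA(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ent}]
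Add a constant to $\phi$ so that $\inf(\phi-\psi)=0$. Then $\cL(\phi)-\cL(\psi)\le\osc(\phi-\psi)$. Apply Proposition \ref{key} with $\tau=0$, and Lemma \ref{mono}.
\end{proof}

\section{K\"ahler-Ricci soliton}\label{S5}

From now on $\om=\om_{\phi^*}$ is a soliton, $\theta=h_{\phi^*}$, $X=\nabla\theta$ and $H_*=H(\phi^*)=\int\theta\,d\mu$. We normalize $\phi^*$ by $\cL(\phi^*)=H_*$. Let $F_t\in G$ be the flow of $\Re X$, and $G_X$ its centralizer in $G$.

Suppose that $f$ is real and bounded, and that $Z=\nabla f$ is holomorphic on $M^\circ$. By normality $Z$ extends to $M$. Let $g_s\in G$ be the flow of $\Re Z$. Locally $\operatorname{div}_\mu Z=\p_jZ^j-Z\phi^*$, so $\operatorname{div}_\mu Z+f$ is holomorphic on $M^\circ$, hence constant. Since $\cL(g_s^*\phi^*)$ does not depend on $s$, we obtain
\begin{equation}\label{ham}
\frac d{ds}\,g_s^*\phi^*=g_s^*f-\int f\,d\mu .
\end{equation}
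Taking $f=\theta$ and using Theorem \ref{flow}(iv), we find
\begin{equation}\label{self}
\Phi_t\phi^*=F_{-t}^*\phi^*,\qquad \tilde\phi^*_t=F_{-t}^*\phi^*-H_*t,\qquad \p_t\tilde\phi^*_t=-F_{-t}^*\theta .
\end{equation}
We use the middle formula to define $\tilde\phi^*_t$ for all real $t$. Theorem \ref{ent} with $\phi=\phi^*$ shows that $H_*=\inf_\B H$.

\subsection{Metrics of almost minimal entropy}

\begin{lem}\label{dom}
There is a constant $C$ such that for all $\psi\in\Phi_1\B$ and all Borel sets $D$,
\[
\MA(\psi)(D)\le C\mu_\psi(D)+C(H(\psi)-H_*).
\]
\end{lem}
\begin{proof}
Apply Proposition \ref{key} with $\tau=0$ and $\phi=\phi^*+c$, where $\inf(\phi-\psi)=0$. Let $\eps=\osc(\psi-\phi^*)/T$, and take $T$ so large that $\eps\le1$. By \eqref{self} we get $v$ with
\[
\|v\|\le\|\theta\|+1,\qquad \int e^v\MA(\psi)\le1,\qquad \int v\,d\mu_\psi\ge H_*-\eps .
\]
Put $y=h_\psi-v$, so that $e^{-y}\mu_\psi=e^v\MA(\psi)$. Then
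\[
\int(e^{-y}-1+y)\,d\mu_\psi\le H(\psi)-H_*+\eps .
\]
The integrand is nonnegative, and is at least $e^{-y}/2$ where $y\le-2$. Hence $\MA(\psi)\{y\le-2\}\le C(H(\psi)-H_*+\eps)$. On $\{y>-2\}$ we have $\MA(\psi)\le C\mu_\psi$. Let $T\to\infty$.
\end{proof}

We measure the distance to the orbit of $\om$ by
\[
N(\psi)=\inf_{g\in G}\int_M\Big(\frac{d\mu_{g^*\psi}}{d\mu}\Big)^2d\mu\ \ge1 .
\]
It is $G$-invariant, $N(\phi^*)=1$, and $|\log N(\psi)-\log N(\psi')|\le2\osc(\psi-\psi')$.

\begin{lem}\label{gap}
Let $\psi_j\in\Phi_1\B$ satisfy $H(\psi_j)\to H_*$ and $N(\psi_j)\le2$. Then $N(\psi_j)\to1$ and $\inf_{g\in G}\osc(g^*\Phi_1\psi_j-\phi^*)\to0$.
\end{lem}
\begin{proof}
It suffices to prove this along a subsequence. After applying elements of $G$ and adding constants, $u_j=\psi_j-\phi^*$ satisfies
\[
\mu_{\psi_j}=e^{-u_j}\mu,\qquad \int e^{-2u_j}d\mu\le3 .
\]
Then $\sup u_j$ is bounded above. Otherwise, by the compactness of normalized psh metrics, $e^{-u_j}\to0$ in measure along a subsequence, and hence in $L^1(\mu)$. This contradicts $\int e^{-u_j}d\mu=1$.

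We claim that $\limsup_j\int e^{-pu_j}d\mu<\infty$ for every $p$. We use an envelope argument in the manner of Darvas-Di Nezza-Lu \cite{DDL}. Fix $b>1$. Since $\mu_{\psi_j}\{u_j\le-k\}\le3e^{-k}$, Lemma \ref{dom} provides $k$ such that $\MA(\psi_j)\{u_j\le-k\}<b^{-n}$ for all large $j$. Let $P_j=P(\phi^*+bu_j)$, with contact set $D_j$. We have $\frac1bP_j+(1-\frac1b)\phi^*\le\psi_j$, with equality on $D_j$. By Theorem \ref{pp}(ii),
\[
\MA(\psi_j)(D_j)\ge b^{-n}\MA(P_j)(D_j)=b^{-n}.
\]
So $D_j$ meets $\{u_j>-k\}$, and $\sup(P_j-\phi^*)>-bk$. Since $bu_j\ge P_j-\phi^*$, Theorem \ref{pp}(iv) gives $\int e^{-\alpha bu_j}d\mu\le Ce^{\alpha bk}$. As $b$ is arbitrary, the claim follows.

By Proposition \ref{cpt}, we may assume that $\Phi_t\psi_j\to\rho_t$ uniformly for all $t>0$. Monotonicity of the entropy gives $H(\rho_t)=H_*$. By Lemma \ref{mono} and Theorem \ref{BWN}, $\rho_t\in G\cdot\phi^*+\R$ for almost every $t$, hence for all $t>0$ by \eqref{self}. The case $t=1$ is the second assertion.

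By \eqref{self} again, all the $\om_{\rho_t}$ have the same soliton vector field, and they are obtained from one another by its flow. Hence there is $g\in G$ with $\|\mu_{\rho_t}-g^*\mu\|\to0$ as $t\to0$. Along any solution, $\int(h_t)_-d\mu_t=\int(h_t)_-e^{h_t}\MA(\phi_t)\le1/e$. Thus $\int|h_t-H_t|\,d\mu_t\le2H_t+1$, and \eqref{evol} gives
\[
\|\mu_{\Phi_t\psi_j}-\mu_{\psi_j}\|\le(2H(\psi_j)+1)\,t .
\]
Letting $j\to\infty$ and then $t\to0$, we obtain $\|\mu_{\psi_j}-g^*\mu\|\to0$. By the claim, the densities $d\mu_{\psi_j}/d(g^*\mu)$ are bounded in $L^3(g^*\mu)$. So they tend to $1$ in $L^2(g^*\mu)$, and $N(\psi_j)\to1$.
\end{proof}

\subsection{Convergence up to holomorphic transformations}

\begin{prop}\label{orb}
For every $\phi\in\B$, $\inf_{g\in G}\osc(g^*\Phi_t\phi-\phi^*)\to0$ as $t\to\infty$.
\end{prop}
\begin{proof}
By Lemma \ref{gap}, there is $\delta>0$ such that no $\psi\in\Phi_1\B$ has both $N(\psi)=2$ and $H(\psi)\le H_*+\delta$. Put $\phi^s=(1-s)\phi^*+s\phi$ for $s\in[0,1]$. Theorem \ref{ent} gives
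\[
H(\Phi_T\phi^s)\le H_*+\osc(\phi-\phi^*)/T .
\]
So for large $T$ the continuous function $s\mapsto N(\Phi_T\phi^s)$ omits the value $2$. It equals $1$ at $s=0$, hence $N(\Phi_T\phi)<2$. Now apply Lemma \ref{gap} to $\Phi_{T_j}\phi$ for any sequence $T_j\to\infty$.
\end{proof}

\section{Exponential convergence}\label{S6}

The modified flow is the semigroup $\Psi_t=F_t^*\circ\Phi_t$. It satisfies \eqref{conc} and Lemma \ref{LY}, commutes with $G_X$, and fixes $g^*\phi^*$ for every $g\in G_X$. Put $\Delta_X=\Delta+\Re X$. For $\phi\in\B$, the function $u_t=\Psi_t\phi-\phi^*$ solves
\begin{equation}\label{u}
\dot u=\Delta_Xu+u-q,\qquad q=\Delta u-\log\frac{(\om+i\p\db u)^n}{\om^n}\ge0 .
\end{equation}
We may also view \eqref{u} as a linear equation
\begin{equation}\label{lin}
\dot u=a^{j\bar k}u_{j\bar k}+(\Re X)u+u ,
\end{equation}
where $a$ is the mean over $s\in[0,1]$ of the inverse of $\om+s\,i\p\db u$. By Theorem \ref{flow}(i), for $\phi\in\B_A$ and $t$ in a compact subset of $(0,\infty)$, this equation is locally uniformly parabolic on $M^\circ$, with locally uniformly smooth coefficients.

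For $m$ large and divisible, $G$ is a closed subgroup of $GL(H^0(M,-mK_M))$. We record two consequences.
\begin{itemize}
\item[(G1)] The sets $\{g\in G:\osc(g^*\phi^*-\phi^*)\le C\}$ are compact. Indeed, $\cL(g^*\phi^*)=\cL(\phi^*)$ gives $\|g^*\phi^*-\phi^*\|\le C$. So $g$ and $g^{-1}$ distort the sup norm of sections by a bounded factor.
\item[(G2)] The $F_t$ are simultaneously diagonalizable with positive eigenvalues, since $\Im X$ generates a compact torus.
\end{itemize}

\subsection{The linearized flow}

Since $\mu=e^\theta\MA(\phi^*)$, we have $-\int f\Delta_Xf\,d\mu=\int|\db f|^2d\mu$ for real $f\in C_c^\infty(M^\circ)$. Let $S_t=e^{t\Delta_X}$ be the symmetric Markov semigroup of the closure of this form. It is a contraction of every $L^p=L^p(\mu)$, and $S_t1=1$ by \eqref{cut}.

\begin{lem}\label{duh}
Let $u$ be bounded and smooth on $(0,T]\times M^\circ$, with $u_t\to u_0$ in $L^2$ as $t\to0$. Suppose $q:=\Delta_Xu+u-\dot u\ge0$. Then $q$ is integrable, and
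\[
u_t=e^tS_tu_0-\int_0^te^{t-s}S_{t-s}q_s\,ds .
\]
\end{lem}
\begin{proof}
Multiply the equation by $\zeta_k^2(u+\|u\|+1)$ and integrate. Cauchy-Schwarz and \eqref{cut} bound $\iint\zeta_k^2(q+|\db u|^2)$ independently of $k$.

Next, for $f\in C_c^\infty(M^\circ)$, multiply by $\zeta_k^2f_s$, where $f_s=e^{t-s}S_{t-s}f$, and integrate over $s\in(0,t)$. The terms containing $\db\zeta_k$ tend to $0$, because $u$ and $f_s$ are bounded and have finite Dirichlet integral. What remains is the asserted formula tested against $f$.
\end{proof}

\begin{lem}\label{spec}
The operator $-\Delta_X$ has discrete spectrum and bounded eigenfunctions. The eigenvalue $0$ is simple, and all other eigenvalues are at least $1$. Let $\Lambda_1$ be the real eigenspace for $1$, possibly zero. Let $\Pi$ be the orthogonal projection onto $(\R\oplus\Lambda_1)^\perp$. Then
\begin{equation}\label{dec}
\|e^tS_t\Pi f\|_{L^p}\le Ce^{-\lambda t}\|f\|_{L^p}\qquad(p=1,\infty).
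\end{equation}
For $f\in\Lambda_1$, the field $\nabla f$ is holomorphic and the flow of $\Re\nabla f$ lies in $G_X$.
\end{lem}
\begin{proof}
Choose $\chi$ as in \eqref{chi} with $\Psi_1\chi$ bounded. Put $\chi_R=\max(\chi,\phi^*-R)$ and $K=\{\chi\ge\phi^*-R\}$. By \eqref{u} and Lemma \ref{duh},
\[
-C\le\Psi_1\chi_R-\phi^*\le eS_1(\chi_R-\phi^*)\le-eR\,S_1\mathbf 1_{M\setminus K}.
\]
So for any $\eta>0$ we can choose $K$ with $S_1\mathbf 1_{M\setminus K}\le\eta$. The operator $f\mapsto S_1(\mathbf 1_{M\setminus K}f)$ then has norm at most $\eta$ on $L^\infty$. By Cauchy-Schwarz, its norm on $L^2$ is at most $\sqrt\eta$.

By interior estimates, $f\mapsto\mathbf 1_KS_1f$ is bounded from $L^2$ to $L^\infty$ and compact on $L^2$. Its adjoint is compact too. Hence $S_1$ is a norm limit of compact operators, and the spectrum is discrete. Moreover,
\[
S_2=S'+S'',\qquad S'=S_1\mathbf 1_{M\setminus K}S_1,\qquad S''=S_1\mathbf 1_KS_1:L^2\to L^\infty .
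\]
If $S_2f=\kappa f$ and $\sqrt\eta<\kappa$, then $f=(\kappa-S')^{-1}S''f$ is bounded. The location of the eigenvalues follows from Lemma \ref{poin}.

The decomposition also gives $\|S_2f\|\le\eta\|f\|+C_\eta\|f\|_{L^2}$. Take $\eta<e^{-2(1+\lambda)}$ and iterate, using $\|S_t\Pi f\|_{L^2}\le e^{-(1+\lambda)t}\|f\|_{L^2}$. This proves \eqref{dec} for $p=\infty$. The case $p=1$ follows by duality.

If $f\in\Lambda_1$, then equality holds in Lemma \ref{poin}, so $\nabla f$ is holomorphic. As in Section \ref{S5}, $f+\operatorname{div}_\mu\nabla f=f+\Delta f+\bar Xf$ is constant. Its imaginary part shows that $(\Im X)f$ is constant. So the holomorphic isometries generated by $\Im X$ preserve $\nabla f$, and $[X,\nabla f]=0$.
\end{proof}

\subsection{Local stability}

Put $\nu=3\lambda/4$.

\begin{prop}\label{loc}
There are $\eps_0,C>0$ with the following property. If $\phi\in\B$ and $\osc(\phi-\phi^*)\le\eps\le\eps_0$, then there is $g\in G_X$ with
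\[
\|g^*\phi^*-\phi^*\|\le C\eps,\qquad \osc(\Psi_t\phi-g^*\phi^*)\le C\eps e^{-\nu t}\quad(t\ge0).
\]
\end{prop}
\begin{proof}
We first find $T,C_1,\eps_0$ such that, for $\phi$ as in the statement, some $g\in G_X$ satisfies
\begin{equation}\label{step}
\|g^*\phi^*-\phi^*\|\le C_1\eps,\qquad \osc(\Psi_T\phi-g^*\phi^*)\le e^{-\nu T}\eps .
\end{equation}
By Lemma \ref{spec}, there is $C_1$ such that whenever $\|w_1\|\le e$,
\begin{equation}\label{split}
e^{t-1}S_{t-1}w_1=ce^t+f+r_t\qquad(t\ge1),
\end{equation}
with $c\in\R$, $f\in\Lambda_1$, $\|f\|\le C_1$ and $\|r_t\|\le C_1e^{-\lambda t}$. Fix $T\ge2$ with $2eC_1e^{-\lambda(T-1)}<e^{-\nu T}$.

Suppose \eqref{step} fails for a sequence $\phi_j$ with $\eps_j\to0$. After adding constants, $\|\phi_j-\phi^*\|\le\eps_j$. The functions $w^j_t=(\Psi_t\phi_j-\phi^*)/\eps_j$ satisfy $|w^j_t|\le e^t$. They solve equations \eqref{lin} whose second order parts tend to $\Delta$ locally smoothly. A subsequence therefore converges in $C^\infty_{loc}((0,\infty)\times M^\circ)$ to a solution of $\dot w=\Delta_Xw+w$ with $|w_t|\le e^t$. By Lemma \ref{duh}, $w_t$ has the form \eqref{split}.

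Let $g_j\in G_X$ be the time-$\eps_j$ flow of $\Re\nabla f$. By \eqref{ham}, $\|g_j^*\phi^*-\phi^*\|\le C_1\eps_j$ and $(g_j^*\phi^*-\phi^*)/\eps_j\to f$ locally uniformly on $M^\circ$. The family $\psi^j_t=g_j^*\phi^*+\eps_jce^t$ is an exact solution of the modified flow. At time $T-1$, the quotient $(\Psi_t\phi_j-\psi^j_t)/\eps_j$ is uniformly bounded on $M$ and tends locally uniformly to $r_{T-1}$. Lemma \ref{LY}, with $\eta$ arbitrarily small, gives
\[
\limsup_j\eps_j^{-1}\|\Psi_T\phi_j-\psi^j_T\|\le e\|r_{T-1}\|<\tfrac12e^{-\nu T}.
\]
So \eqref{step} holds for large $j$, a contradiction.

Since $G_X$ commutes with $\Psi_t$ and preserves sup norms of differences, \eqref{step} can be iterated. We get $g_k\in G_X$, with $g_0=1$, such that
\[
\osc(\Psi_{kT}\phi-g_k^*\phi^*)\le e^{-\nu kT}\eps,\qquad \|g_{k+1}^*\phi^*-g_k^*\phi^*\|\le C_1e^{-\nu kT}\eps .
\]
By (G1), a subsequence of $g_k$ converges to some $g\in G_X$. This $g$ has the required properties.
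\end{proof}

\subsection{The sharp rate}

To reach the exponent $\lambda$ we need a superlinear bound for $q$. It comes from the case $\tau=1$ of Proposition \ref{key}.

\begin{lem}\label{32}
If $\phi\in\B$ and $\osc(\phi-\phi^*)\le\eps\le1$, then
\[
\int_0^\infty(H(\Phi_t\phi)-H_*)\,dt\le C\eps\big(\sqrt\eps+\|\MA(\phi)-\MA(\phi^*)\|\big).
\]
\end{lem}
\begin{proof}
We may assume $-\eps\le u:=\phi-\phi^*\le0$. Define $U$ and $W_1$ using $\psi=\tilde\phi^*_{-1}$, for which $H(\psi)=H_*$ and $\cL(\psi)=\cL(\phi^*)+H_*$. Proposition \ref{key} with initial datum $\psi$, $\tau=0$ and $T=1$ gives $W_1(\phi^*)\le1$.

Since $W_1(\phi+c)=e^{-c}W_1(\phi)$, we may apply Proposition \ref{key} with $\tau=1$ to $\phi+\log W_1(\phi)$. Letting $T\to\infty$ and using Jensen's inequality, we get
\begin{equation}\label{a}
\int_0^\infty(H_t-H_*)\,dt\le\cL(\phi)-\cL(\phi^*)+\log W_1(\phi)\le\int u\,d\mu+W_1(\phi)-1 .
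\end{equation}

The metric $\phi^*$ is invariant under $\Im X$, so $s\mapsto\tilde\phi^*_{s-1}$ is the geodesic from $\psi$ to $\phi^*$. It therefore dominates the subgeodesic $P(\phi-\sigma,\psi)+s\sigma$. Take $s=1-\delta$ with $\delta=\sqrt\eps$. At a point where $P(\phi-\sigma,\psi)=\phi-\sigma$, we get $\phi-\delta\sigma\le\tilde\phi^*_{-\delta}$. Hence at such a point
\[
\sigma\ge-\theta^\delta-\delta,\qquad\text{where}\quad \theta^\delta=\frac1\delta\int_0^\delta F_s^*\theta\,ds .
\]
Apply \eqref{U1} to $\varphi'=\phi-\sigma$ and $\varphi=\phi^*-\sigma$, and integrate against $e^{-\sigma}d\sigma$. This yields
\begin{equation}\label{b}
W_1(\phi)\le1+\int(-u)\,e^{\theta^\delta+\delta}\MA(\phi).
\end{equation}
We have $\theta^\delta\ge\theta$, because $(\Re X)\theta\ge0$. We also have $\int(\theta^\delta-\theta)\,d\mu\le C\delta$, because $\theta$ is bounded and $F_{-s}^*\mu=e^{O(s)}\mu$ by \eqref{ham}. Since $e^\theta\MA(\phi^*)=\mu$, the integral in \eqref{b} is at most
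\[
-\int u\,d\mu+C\eps\big(\delta+\|\MA(\phi)-\MA(\phi^*)\|\big).
\]
Insert this in \eqref{a}.
\end{proof}

\begin{prop}\label{sharp}
Let $\phi\in\B$ and $\eps\le1$. Suppose that $u_t=\Psi_t\phi-\phi^*$ satisfies $\osc u_t\le\eps e^{-\nu t}$ for all $t\ge0$. Then $Q_t=\int q_t\,d\mu$ satisfies
\begin{equation}\label{Q}
\int_0^\infty e^{\lambda t}Q_t\,dt\le C\eps\big(\sqrt\eps+\|\MA(\phi)-\MA(\phi^*)\|\big).
\end{equation}
Moreover $\osc u_t\le C\eps e^{-\lambda t}$. For $t\ge2$ and compact $K\subset M^\circ$, we also have $\|i\p\db u_t\|_{C^k(K)}\le C_{k,K}\eps e^{-\lambda t}$.
\end{prop}
\begin{proof}
Put $\eps_t=\eps e^{-\nu t}$, $\bar u_t=\int u_t\,d\mu$ and $R_t=\int_t^\infty Q_s\,ds$. Let
\[
y_t=\bar u_t-\cL(\Psi_t\phi)+H_*=\log\int e^{-(u_t-\bar u_t)}d\mu\in[0,\eps_t^2].
\]
Lemma \ref{duh} gives $\frac d{dt}\bar u=\bar u-Q$. With \eqref{evol}, this gives $\dot y=y-Q+H_t-H_*$. Integrate over $[t,\infty)$ and apply Lemma \ref{32} to $\Psi_t\phi$:
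\begin{equation}\label{R}
R_t\le C\eps_t\big(\sqrt{\eps_t}+\|\MA(\Psi_t\phi)-\MA(\phi^*)\|\big).
\end{equation}
In particular $R_t\le C\eps_t$. Since $\int\Delta u_t\,\om^n=0$, Pinsker's inequality gives, for $t>0$,
\[
\|\MA(\Psi_t\phi)-\MA(\phi^*)\|^2\le2\int q_t\MA(\phi^*)\le CQ_t .
\]
For $t\ge1$ there is $t'\in(t-1,t)$ with $Q_{t'}\le R_{t-1}\le C\eps_t$. Applying \eqref{R} at $t'$, we obtain
\begin{equation}\label{R2}
R_t\le C\eps_t^{3/2}=C\eps^{3/2}e^{-9\lambda t/8}\qquad(t\ge1).
\end{equation}
Together with \eqref{R} at $t=0$, this proves \eqref{Q}.

Now use Lemma \ref{duh}. By \eqref{dec} and \eqref{Q}, $\|\Pi u_t\|_{L^1}\le C\eps e^{-\lambda t}$. The $\Lambda_1$-component of $u_t$ tends to $0$ and has derivative $O(Q_t)$, so it is $O(R_t)$. Hence, for $t\ge1$, the function $w_s=u_s-e^{s-t}\bar u_t$ satisfies
\[
\|w_s\|_{L^1}\le C\eps e^{-\lambda t}\qquad(t\le s\le t+1).
\]
This function solves \eqref{lin}, whose coefficients are locally uniformly controlled because $\osc u_s\le1$ for all $s$. Interior estimates bound $w_{t+1}$ in $C^k(K)$ by $C_{k,K}\eps e^{-\lambda t}$. This proves the last assertion.

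Finally $\|w_{t+1}\|\le e\osc u_t$, so Lemma \ref{LY} gives
\[
\osc u_{t+2}\le2\|w_{t+2}\|\le C_\eta\,\eps e^{-\lambda t}+2e\eta\osc u_t .
\]
Choose $2e\eta<e^{-2\lambda}$ and iterate.
\end{proof}

\begin{prop}\label{opt}
Assertion \textup{(iii)} of Theorem \ref{main} holds.
\end{prop}
\begin{proof}
Let $f$ be an eigenfunction for $1+\lambda$. Choose $f_0\in C_c^\infty(M^\circ)$ with $\int f_0f\,d\mu=1$. For small $\eps$, the metric $\phi^\eps=\phi^*+\eps f_0$ lies in $\B$. Let $g_\eps\in G_X$ be given by Proposition \ref{loc}.

By (G1), along a sequence $\eps\to0$, $g_\eps$ tends to an element fixing $\phi^*$. After composing with its inverse, we may assume $g_\eps\to1$. The functions $(g_\eps^*\phi^*-\phi^*)/\eps$ are uniformly bounded. Along a further subsequence, they converge locally smoothly to a bounded solution of $\Delta_Xw+w=0$. By Lemma \ref{duh}, $w\in\Lambda_1$, so $w$ is orthogonal to $f$.

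Put $\psi^\eps=(g_\eps^{-1})^*\phi^\eps$ and $u_t=\Psi_t\psi^\eps-\phi^*$. By the above, $\int u_0f\,d\mu=\eps+o(\eps)$. Also $\|\MA(\psi^\eps)-\MA(\phi^*)\|\to0$, since these probability measures converge locally smoothly on $M^\circ$. Proposition \ref{sharp} applies with $C\eps$ in place of $\eps$. By Lemma \ref{duh} and \eqref{Q},
\[
\Big|e^{\lambda t}\int u_tf\,d\mu-\int u_0f\,d\mu\Big|\le\|f\|\int_0^\infty e^{\lambda s}Q_s\,ds=o(\eps),
\]
uniformly in $t$. Since $\int f\,d\mu=0$, this gives $\osc u_t\ge c\,\eps e^{-\lambda t}$ for small $\eps$ in the sequence.
\end{proof}

\subsection{Removal of the holomorphic transformations}

\begin{prop}\label{glob}
For every $\phi\in\B$ there is $g\in G_X$ such that the estimates of Theorem \ref{main}\textup{(i)} hold with $\phi(t)=\Psi_t\phi$ and $\phi_\infty=g^*\phi^*$.
\end{prop}
\begin{proof}
For $k\in G$ put $k_t=F_{-t}\circ k\circ F_t$. Then $\Psi_t(k^*\psi)=k_t^*\Psi_t\psi$ for all $\psi\in\B$.

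If $k$ is near the identity, then $k^*\phi^*$ is uniformly near $\phi^*$, since $\phi^*$ is continuous. By Proposition \ref{loc}, $\osc(k_t^*\phi^*-\phi^*)$ is then bounded for $t\ge0$. By (G1), $\{k_t\}_{t\ge0}$ is relatively compact. The elements $k$ with this last property form a subgroup, which contains a neighborhood of the identity and so equals $G$. In the basis of (G2), each entry of $k_t$ is a constant multiple of a real exponential in $t$. Hence $k_t$ converges to some $k_\infty\in G_X$.

By Proposition \ref{orb}, there are $T>0$, $k\in G$ and $\psi\in\B$ with $\Psi_T\phi=k^*\psi$ and $\osc(\psi-\phi^*)\le\eps_0$. By Proposition \ref{loc}, $\Psi_t\psi$ converges uniformly, modulo constants, to a point of $G_X\cdot\phi^*$. The same is therefore true of $\Psi_{T+t}\phi=k_t^*\Psi_t\psi$. Call its limit $g^*\phi^*$, with $g\in G_X$. Now apply Propositions \ref{loc} and \ref{sharp} to $(g^{-1})^*\Psi_{T'}\phi$ for large $T'$.
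\end{proof}

\section{Weak flow}\label{S7}

\begin{lem}\label{lct}
Let $\phi\in\PSH$. If $\int e^{-\phi}<\infty$, then $\Phi_t\phi\in\B$ for large $t$. If $\int e^{-\phi}=\infty$, then $\int e^{-\Phi_t\phi}=\infty$ for all $t$.
\end{lem}
\begin{proof}
The first statement follows from Theorem \ref{pp}(vi) and Lemma \ref{smooth}. For $\phi\in\B$, \eqref{evol} and $H\ge0$ give $\cL(\Phi_t\phi)\le e^t\cL(\phi)$. By monotone convergence this holds for all $\phi\in\PSH$, which proves the second statement.
\end{proof}

\begin{lem}\label{cont}
If $\phi_j\in\PSH$ tends to $\phi\in\B$ in $L^1$, then $\|\Phi_t\phi_j-\Phi_t\phi\|\to0$ for every $t>0$.
\end{lem}
\begin{proof}
By Theorem \ref{pp}(v), Proposition \ref{cpt} applies to any subsequence. Let $\rho_t$ be a resulting limit. We must show that $\rho_t=\Phi_t\phi$.

The upper semicontinuous regularizations of $\sup_{i\ge j}\phi_i$ lie in $\B$ and decrease to $\phi$. So $\rho_t\le\Phi_t\phi$ by Theorem \ref{flow}(iii).

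Passing to the limit in \eqref{low} gives $\rho_s\ge\phi-o(1)$ as $s\to0$. Hence $\rho_{t+s}=\Phi_t\rho_s\ge\Phi_t\phi-o(1)$. Letting $s\to0$ gives $\rho_t\ge\Phi_t\phi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{KE}]
Assertion (i) follows from Lemma \ref{lct} and Proposition \ref{glob}. Assertion (iii) is Proposition \ref{opt}.

For (ii), Lemma \ref{lct} shows that $e^{-g^*\phi(t)}$ is not integrable, for any $t$ and any automorphism $g$. By Theorem \ref{pp}(v), no sequence of such metrics converges, modulo constants, to a bounded one.

For (iv), let $\phi_j\to\phi\in\B$ in $L^1$. By Theorem \ref{pp}(v), assertion (i) applies to $\phi_j$ for large $j$. Given $\eps\le\eps_0$, choose $T$ with $\osc(\Psi_T\phi-\phi_\infty)<\eps$. By Lemma \ref{cont}, $\osc(\Psi_T\phi_j-\phi_\infty)<\eps$ for large $j$. Proposition \ref{loc}, applied at $\phi_\infty\in G_X\cdot\phi^*$, shows that the limit of the flow of $\phi_j$ is within $C\eps$ of $\phi_\infty$.

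Theorem \ref{KE} is the case $X=0$ of (i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BWN} R. Berman, D. Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.
\bibitem{Be} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015).
\bibitem{BG} S. Boucksom, V. Guedj, \emph{Regularizing properties of the K\"ahler-Ricci flow}, in: An introduction to the K\"ahler-Ricci flow, Lecture Notes in Math. 2086, Springer, 2013.
\bibitem{Cao} H.-D. Cao, \emph{Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).
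\bibitem{CSW} X. Chen, S. Sun, B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
\bibitem{CW} X. Chen, B. Wang, \emph{Space of Ricci flows (II), Part B}, J. Differential Geom. 116 (2020).
\bibitem{CDL} J. Chu, T. Darvas, Y. Liu, \emph{The inverse Monge-Amp\`ere flow on klt Fano varieties}, arXiv:2610.36414.
\bibitem{Da} T. Darvas, \emph{Metric geometry of normal K\"ahler spaces, energy properness, and existence of canonical metrics}, Int. Math. Res. Not. (2017).
\bibitem{DDL} T. Darvas, E. Di Nezza, C. H. Lu, \emph{The metric geometry of singularity types}, J. Reine Angew. Math. 771 (2021).
\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).
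\bibitem{DS} R. Dervan, G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem{DL} E. Di Nezza, C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler-Ricci flow}, Adv. Math. 305 (2017).
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Fu} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem{GuZh} Q. Guan, X. Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015).
\bibitem{GLZ1} V. Guedj, C. H. Lu, A. Zeriahi, \emph{Plurisubharmonic envelopes and supersolutions}, J. Differential Geom. 113 (2019).
\bibitem{GLZ} V. Guedj, C. H. Lu, A. Zeriahi, \emph{Pluripotential K\"ahler-Ricci flows}, Geom. Topol. 24 (2020).
\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).
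\bibitem{GZb} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Math. 26, 2017.
\bibitem{GPS} B. Guo, D. H. Phong, J. Sturm, \emph{On the K\"ahler-Ricci flow on Fano manifolds}, arXiv:2001.06329.
\bibitem{Ham} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{He} W. He, \emph{K\"ahler-Ricci soliton and $H$-functional}, Asian J. Math. 20 (2016).
\bibitem{Hi} H. Hirai, \emph{Generalized gradient flows in Hadamard manifolds and convex optimization on entanglement polytopes}, arXiv:2511.12064.
\bibitem{PSSW} D. H. Phong, J. Song, J. Sturm, B. Weinkove, \emph{The modified K\"ahler-Ricci flow and solitons}, arXiv:0809.0941.
\bibitem{ST} J. Song, G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).
\bibitem{TZZZ} G. Tian, S. Zhang, Z. Zhang, X. Zhu, \emph{Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold}, Trans. Amer. Math. Soc. 365 (2013).
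\bibitem{TZ} G. Tian, X. Zhu, \emph{Convergence of K\"ahler-Ricci flow}, J. Amer. Math. Soc. 20 (2007).
\bibitem{TZ2} G. Tian, X. Zhu, \emph{Convergence of K\"ahler-Ricci flow on Fano manifolds, II}, arXiv:1102.4798.
\bibitem{Zh} K. Zheng, \emph{Stability of K\"ahler-Ricci flow in the space of K\"ahler metrics}, arXiv:1004.2695.
\bibitem{Zhu} X. Zhu, \emph{Stability on K\"ahler-Ricci flow, I}, arXiv:0908.1488.
\end{thebibliography}

\end{document}
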